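# The Gross–Stark conjecture for Artin representations

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove Gross's formula for the Taylor coefficient at $s=0$ of the $p$-adic $L$-function attached to a totally odd Artin character of a totally real field. The character and the prime $p$ are arbitrary, and no $p$-adic regulator is assumed to be non-zero. The formula is deduced from an integral congruence, which extends Gross's refined conjecture from linear characters to Artin representations. The main input is the abelian case of the minus part of the equivariant Tamagawa Number Conjecture.

## Introduction

Let $\chi$ be a totally odd Artin character of a totally real field $K$, and let $r$ be the order of vanishing at $0$ of the complex $L$-function $L_S(\chi,s)$. In 1981, Gross predicted how the corresponding $p$-adic $L$-function behaves at the same point ([Gro81] conjecture 2.12). His prediction splits into two assertions. One is that a certain $p$-adic regulator $R_p$ does not vanish, which is a problem of transcendence. The other, now known as the *Gross–Stark conjecture*, is the formula

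$$L_{p,S}(\chi\omega,s)=\frac{R_p}{R_\infty}\,L_S^*(\chi,0)\,s^r+O(s^{r+1}).$$

Here $R_\infty$ is Stark's regulator and $\omega$ is the Teichmüller character.

For linear $\chi$, the formula is a theorem. Gross treated $K=\mathbb Q$. The case $r=1$ is due to Dasgupta, Darmon and Pollack [DDP11] and Ventullo [Ven15], and that of arbitrary $r$ to Dasgupta, Kakde and Ventullo [DKV18]. Monomial characters follow at once.

The general case does not. Brauer's theorem expresses the $p$-adic $L$-function as a quotient of products of abelian ones, and if a regulator in the denominator vanishes, the abelian formulas only yield $0/0$. Greenberg [Gre83] already raised this issue for $r=0$. For odd $p$, Burns showed that the order of vanishing is at least $r$. He also obtained the formula under the assumption of Gross's order of vanishing conjecture ([Bur20] theorem 2.6). More recently, Ellerbrock and Nickel [EN] proved the formula unconditionally for $r=0$ and odd $p$.

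We prove the formula for all $\chi$, $r$ and $p$. The idea is to apply Brauer induction to a quantity which never vanishes: the ratio of a complex leading coefficient to a determinant attached to the Weil-étale complex. For linear characters, this ratio varies in families as a *unit* of a group ring. That is the content of the minus part of the equivariant Tamagawa Number Conjecture (eTNC) for abelian extensions. It was deduced from the work [DK23], [DKSW] on the Brumer–Stark conjecture by Bullach, Burns, Daoud and Seo [BBDS] away from $2$, and by Dasgupta, Kakde and Silliman [DKS] in general. Units can be divided by one another, so the same property holds for every $\chi$. A regulator then has to be computed only once, for $\chi$ itself.

Several ingredients come from earlier work. The passage from the eTNC to congruences by means of Bockstein maps is due to Burns [Bur07] (see also [BKS16] and [Bur20]). Nickel [Nic] used a reduction to abelian extensions to prove the strong Stark conjecture for totally odd characters at odd primes. Comparing power series at almost all cyclotomic twists of a Brauer decomposition is a technique used by Mejías Gil ([MG22], subsection *Reduction steps*).

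Chapter 0 collects some preliminaries, and chapter 1 states the two main theorems. Chapter 2 introduces the ratio described above and establishes its behaviour in families. The theorems are proved in chapter 3, and chapter 4 lists the cases of Gross's conjecture which are new. The non-vanishing of $R_p$ for $r\ge 2$ is not addressed and remains open.

## 0 Notation, conventions and preliminaries

The following conventions apply throughout:

- $p$ is any prime. We fix an isomorphism $\mathbb C_p\cong\mathbb C$ and treat it as an identification.
- For each place $v$ of the base field we fix a prolongation to an algebraic closure. If $G$ is a Galois group over the base field, $G_v$ denotes the resulting decomposition group.
- $S_\infty$ and $S_p$ are the sets of archimedean and $p$-adic places. $S_f$ is the set of finite places in $S$.
- The local reciprocity map $\operatorname{rec}_v$ sends uniformisers to arithmetic Frobenius elements.
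- Groups act diagonally on tensor products. $M^G$ and $M_G$ denote invariants and coinvariants.
- *Almost all* means all but finitely many.

### 0.1 Artin $L$-series

Let $K$ be totally real and $\chi$ an Artin character of $K$ afforded by $V$. Let $S$ be a finite set of places containing $S_\infty$ and those at which $\chi$ ramifies. For a finite set $T$ disjoint from $S$, we put

$$L_{S,T}(\chi,s)=L_S(\chi,s)\prod_{v\in T}\det(1-Nv^{1-s}\operatorname{Frob}_v\mid V).$$

The factors at $T$ do not vanish at $0$. An asterisk denotes the leading coefficient at $0$.

The character $\chi$ is **totally odd** if all complex conjugations act on $V$ as $-1$. In that case, [Tat84] proposition I.3.4 gives

$$\operatorname{ord}_{s=0}L_{S,T}(\chi,s)=\sum_{v\in S_f}\dim V^{G_v}.\tag{0.1}$$

**Lemma 0.1.1.** *Let $c$ be a central element of order $2$ of a finite group $G$, and let $\chi$ be a character with $\chi(c)=-\chi(1)$. Then*

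$$\chi=\sum_i n_i\operatorname{Ind}_{G_i}^G\varphi_i,$$

*where $n_i\in\mathbb Z$, each $G_i$ contains $c$, and each $\varphi_i$ is a linear character with $\varphi_i(c)=-1$.*

*Proof.* Start with any decomposition given by Brauer's theorem. If $c\notin G_i$, then the induction of $\varphi_i$ to $G_i\times\langle c\rangle$ is a sum of two linear characters. We may therefore assume that $c\in G_i$ for all $i$. Now $c$ acts on $\operatorname{Ind}\varphi_i$ as the scalar $\varphi_i(c)$, so the terms with $\varphi_i(c)=1$ add up to zero and can be discarded. ∎

### 0.2 $p$-adic $L$-functions

Let $\Gamma$ be the Galois group of the cyclotomic $\mathbb Z_p$-extension $\bigcup_nK_n$ of $K$. Write the cyclotomic character as $\omega\kappa$, where $\omega$ has finite order and $\kappa\colon\Gamma\to1+2p\mathbb Z_p$.

Suppose that $S\supseteq S_p$ and that $T$ contains two places of different residue characteristic. Let $K'/K$ be a finite totally real extension, and let $\varphi$ be a totally odd linear character of $K'$, unramified outside $S$, with values in a $p$-adic ring of integers $\mathcal O$. By [DR80], there is an element $\theta_\varphi\in\mathcal O[[\Gamma]]$ such that

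$$\psi(\theta_\varphi)=L_{S,T}(\varphi\psi,0)\quad\text{and}\quad\kappa^{-s}(\theta_\varphi)=L_{p,S,T}(\varphi\omega,s)\tag{0.2}$$

for all characters $\psi$ of $\Gamma$ of finite order and all $s\in\mathbb Z_p$. Here $S$, $T$ and $\psi$ are pulled back to $K'$.

For $\chi$ as in lemma 0.1.1, one defines $L_{p,S,T}(\chi\omega,s)=\prod_iL_{p,S,T}(\varphi_i\omega,s)^{n_i}$, following [Gre83]. This function is the product of $L_{p,S}(\chi\omega,s)$ with the factors $\det(1-Nv\,\kappa(\operatorname{Frob}_v)^{-s}\operatorname{Frob}_v\mid V)$ for $v\in T$. At $s=0$, these take the same values as their complex counterparts.

### 0.3 Modified determinants

Let $A$ be an endomorphism of a finite-dimensional vector space $Z$ and $\lambda\colon\ker A\to\operatorname{coker}A$ an isomorphism. Choose a projection $\pi\colon Z\to\ker A$ and a section $\sigma\colon\operatorname{coker}A\to Z$, and set

$$D(A,\lambda)=\det(A+\sigma\lambda\pi)\neq0.$$

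Let $(u_i)$ be a basis of $\ker A$, and complete it to a basis of $Z$ by elements $z_j\in\ker\pi$. Then $A+\sigma\lambda\pi$ maps $\bigwedge u_i\wedge\bigwedge z_j$ to $\bigwedge\sigma\lambda(u_i)\wedge\bigwedge Az_j$. This shows that $D(A,\lambda)$ is independent of $\pi$ and $\sigma$. It is multiplicative in direct sums, and it equals $\det A$ when $A$ is invertible.

## 1 Formulation of the results

**Setting A.** We consider:

- A finite Galois CM extension $L$ of a totally real field $K$, and a totally odd character $\chi$ of $\operatorname{Gal}(L/K)$.
- A finite set of places $S$ of $K$ containing $S_\infty$ and the places ramified in $L$. We let $r$ be the number in (0.1).
- A finite set $T$, disjoint from $S\cup S_p$, containing two places of different residue characteristic.
- The ring of integers $\mathcal O$ of a finite extension of $\mathbb Q_p$ containing the $[L:K]$-th roots of unity, and an $\mathcal O$-lattice $W$ affording $\chi$. We put $V=\mathbb C_p\otimes_{\mathcal O}W$ and $W^*=\operatorname{Hom}_{\mathcal O}(W,\mathcal O)$.
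- A finite abelian totally real extension $F/K$ unramified outside $S$. We denote its Galois group by $\Delta$ and the augmentation ideal of $\mathcal O[\Delta]$ by $I$.

The compositum $H=LF$ is a CM field. We write $G=\operatorname{Gal}(H/K)$ and denote complex conjugation by $c\in G$.

### 1.1 Regulators

Let $U_H$ be the group of $S$-units of $H$ which are congruent to $1$ at all places above $T$. It is torsion-free. By Dirichlet's theorem, the $\mathcal O$-module

$$(W\otimes_{\mathbb Z}U_H)^G=(W\otimes_{\mathbb Z}U_L)^{\operatorname{Gal}(L/K)}$$

is free of rank $r$.

Let $u$ be an element of this module, $v\in S_f$ and $\tau\in(W^*)^{G_v}$. Then $\tau(u)$ lies in $\mathcal O\otimes U_H^{G_v}$. Since the decomposition field at $v$ embeds into $K_v$, we may regard $\tau(u)$ as an element of $\mathcal O\otimes K_v^\times$.

Choose a basis $u_1,\dots,u_r$ of $(W\otimes U_H)^G$, and a basis $\tau_1,\dots,\tau_r$ of $\bigoplus_{v\in S_f}(W^*)^{G_v}$ with $\tau_j\in(W^*)^{G_{v_j}}$. Set

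$$u_{ij}=\tau_j(u_i)\in\mathcal O\otimes K_{v_j}^\times.$$

These data can be chosen independently of $F$.

We extend the following homomorphisms on $K_v^\times$ by $\mathcal O$-linearity:

$$\ell_v(a)=-\log|a|_v,\qquad\ell_{v,p}(a)=\log_p\kappa(\operatorname{rec}_va),\qquad\ell_{v,\Delta}(a)=1-\operatorname{rec}_v(a)\in I/I^2.$$

Note that $\ell_{v,p}(a)=-\log_p|a|_{v,p}$, where $|\cdot|_{v,p}$ is the $p$-adic absolute value of [Gro81].

**Definition 1.1.1.** Setting A. The complex, $p$-adic and integral **regulators** are

$$R_\infty=\det\big(\ell_{v_j}(u_{ij})\big),\qquad R_p=\det\big(\ell_{v_j,p}(u_{ij})\big),\qquad R_\Delta=\det\big(\ell_{v_j,\Delta}(u_{ij})\big)\in I^r/I^{r+1}.$$

If $r=0$, all three are equal to $1$. □

One has $R_\infty\ne0$, and $R_p/R_\infty$ is the quotient of Gross's regulator by Stark's (see remark 2.1.2).

### 1.2 The main theorems

Let $\theta_F(\chi)\in\mathbb C_p[\Delta]$ be the element determined by

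$$\psi(\theta_F(\chi))=L_{S,T}(\chi\psi,0)\quad\text{for all characters }\psi\text{ of }\Delta.$$

**Theorem 1.2.1.** *Setting A. The number $h=L^*_{S,T}(\chi,0)/R_\infty$ lies in $\mathcal O$, the element $\theta_F(\chi)$ lies in $I^r\subseteq\mathcal O[\Delta]$, and*

$$\theta_F(\chi)\equiv h\,R_\Delta\pmod{I^{r+1}}.$$

For linear $\chi$, this is the $\chi$-component of the refinement proposed in [Gro88], which is known by [DKS].

**Theorem 1.2.2.** *Setting A with $S\supseteq S_p$. The function $L_{p,S}(\chi\omega,s)$ is analytic at $s=0$, and*

$$L_{p,S}(\chi\omega,s)=\frac{R_p}{R_\infty}\,L_S^*(\chi,0)\,s^r+O(s^{r+1}).$$

## 2 The comparison constant

### 2.1 The complex

Let $Y_H$ be the free abelian group on the places of $H$ above $S$, and $X_H\subseteq Y_H$ the subgroup of elements of degree zero. The Dirichlet regulator map

$$\lambda\colon\mathbb C\otimes U_H\to\mathbb C\otimes X_H,\qquad u\mapsto-\sum_w\log|u|_w\,w$$

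is a $G$-equivariant isomorphism.

Let $C_H$ be the $T$-modified Weil-étale complex of $\mathbb G_m$ over $\mathcal O_{H,S}$, tensored with $\mathbb Z_p$. We use the following properties (see [BKS16] sections 2 and 3 and [BKS17] section 2):

i) $C_H$ is a perfect complex of $\mathbb Z_p[G]$-modules which is acyclic outside degrees $0$ and $1$. One has $H^0(C_H)=\mathbb Z_p\otimes U_H$, and $H^1(C_H)$ is an extension of $\mathbb Z_p\otimes X_H$ by a finite module.

ii) The restriction of $C_H$ to a subgroup $G'\leq G$ is the complex attached to $H/H^{G'}$ and the places above $S$ and $T$.

iii) If $N$ is normal in $G$, then $\mathbb Z_p[G/N]\otimes^{\mathbb L}_{\mathbb Z_p[G]}C_H\cong C_{H^N}$. The resulting morphism $C_H\to C_{H^N}$ induces the norm on units and the restriction of places on $X_H$. These maps commute with $\lambda$.

iv) There is a natural morphism from $C_H$ to the complex for $S\cup S_p$, which induces the inclusions on units and on divisors. The latter complex maps to $R\mathrm{Hom}_{\mathbb Z_p}(R\Gamma_c(\mathcal O_{H,S\cup S_p},\mathbb Z_p),\mathbb Z_p)[-2]$, and this map is the one which forgets $T$.

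Let $v\in S_f$ and let $w$ be its chosen prolongation to $H$. Dualise the canonical map $R\Gamma(H_w,\mathbb Z_p)[-1]\to R\Gamma_c$ and apply local duality. Together with iv), this gives a morphism

$$\operatorname{loc}_v\colon C_H\to\operatorname{Ind}_{G_v}^GR\Gamma(H_w,\mathbb Z_p(1))[1].\tag{2.1}$$

Up to signs which depend only on conventions, it induces the localisation of units on $H^0$. On $H^1$, it induces the projection onto the divisors supported above $v$, via the local invariant maps.

Since $H^0(C_H)$ is torsion-free, $C_H$ is represented by a complex $[P^0\to P^1]$ of finitely generated projective modules in degrees $0$ and $1$. By Dirichlet's theorem, $P^0$ and $P^1$ have the same character, so they are isomorphic ([Ser77] section 16.1). After adding an acyclic summand, we may therefore fix a representative

$$[P\xrightarrow{A}P],\qquad P=\mathbb Z_p[G]^n.$$

For a $\mathbb Z_p[G]$-module $M$, write $P_M=(M\otimes_{\mathbb Z_p}P)_G\cong M^n$, and let $A_M$ be the endomorphism of $P_M$ induced by $A$.

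If $V_\rho$ is a $\mathbb C_p$-representation of $G$ with character $\rho$, we abbreviate $A_{V_\rho}$ to $A_\rho$. Its kernel is $(V_\rho\otimes U_H)_G$ and its cokernel is $(V_\rho\otimes X_H)_G$. Hence $\lambda$ induces an isomorphism $\lambda_\rho\colon\ker A_\rho\to\operatorname{coker}A_\rho$.

**Lemma 2.1.1.** *Setting A. The following hold:*

*i) The norm $N_G=\sum_{\sigma\in G}\sigma$ identifies $\ker A_W$ with $(W\otimes U_H)^G$.*

*ii) The maps*

$$\operatorname{coker}A_W\to(W\otimes X_H)_G\to\bigoplus_{v\in S_f}W_{G_v}$$

*are surjective with finite kernels. In particular, $\tau_1,\dots,\tau_r$ define a basis of $\operatorname{Hom}_{\mathcal O}(\operatorname{coker}A_W,\mathcal O)$.*

*iii) Under these identifications, $\tau_j(\lambda_\chi(u_i))=\ell_{v_j}(u_{ij})$.*

*Proof.* Since $P$ is free, $N_G$ is an isomorphism $(W\otimes P)_G\to(W\otimes P)^G$. The functor $(W\otimes-)^G$ is left exact, and i) follows.

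The cokernel of $A_W$ is $(W\otimes H^1(C_H))_G$, so the first map in ii) is surjective with finite kernel. The projection of $X_H$ to the divisors supported at finite places is also surjective. Its kernel consists of archimedean divisors, on which $c$ acts trivially. As $c$ acts on $W$ as $-1$, this kernel contributes a finite module.

For iii), write $v=v_j$ and let $y\in V_{G_v}$ be the $v$-component of $x=\lambda_\chi(u_i)$. Then $N_Gx=\lambda(u_i)$. We apply $\tau_j$ to the coefficient of $w$ on both sides. On the left we obtain $|G_v|\,\tau_j(y)$. On the right we obtain $-\log|u_{ij}|_w=|G_v|\,\ell_v(u_{ij})$. ∎

**Remark 2.1.2.** Part iii) shows that $R_\infty\neq0$. The same computation applies to Gross's map $\lambda_p(u)=-\sum_w\log_p|u|_{w,p}\,w$. Thus $R_p/R_\infty$ is the determinant of $\lambda^{-1}\lambda_p$ on $(V\otimes U_H)^G$. In particular, it depends neither on $T$, nor on $W$, nor on the chosen bases. □

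### 2.2 The abelian case

**Definition 2.2.1.** Setting A. The **comparison constant** of a totally odd character $\rho$ of $G$ is

$$\varepsilon(\rho)=\frac{L^*_{S,T}(\rho,0)}{D(A_\rho,\lambda_\rho)}\in\mathbb C_p^\times.$$

It is multiplicative in $\rho$, and we extend it accordingly to virtual characters. □

The next result is our arithmetic input. It is the $p$-part of [DKS] theorem 1, in its equivalent form as the minus part of the leading term conjecture of [BKS16] (see [DKS] section 1.1). That conjecture is independent of $S$ and $T$.

**Theorem 2.2.2** (Dasgupta, Kakde, Silliman). *Let $H'/K'$ be a finite abelian CM extension of a totally real field, with group $G'$ and with $S$ and $T$ as above. Let $[P'\xrightarrow{A'}P']$ represent $C_{H'}$, with $P'$ free of finite rank. Then there exists $y\in\mathbb Z_p[G']^\times$ such that*

$$L^*_{S,T}(\xi,0)=\xi(y)\,D(A'_\xi,\lambda_\xi)$$

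*for every totally odd linear character $\xi$ of $G'$.*

Indeed, the conjecture says that the equivariant leading term generates the image of $\det C_{H'}$ under the trivialisation defined by $\lambda$. The numbers $D(A'_\xi,\lambda_\xi)$ are the components of the image of the obvious generator. A unit of $\mathbb Z_p[G']/(1+c)$ lifts to a unit of the semilocal ring $\mathbb Z_p[G']$. We stress that characters with $L_{S,T}(\xi,0)=0$ are included.

The sign of the map $H^1(C_{H'})\to\mathbb Z_p\otimes X_{H'}$ is understood to be the one for which the conjecture takes this form. It only affects a sign $\eta$ below, which we shall determine directly.

### 2.3 Variation under twists

**Proposition 2.3.1.** *Setting A. There exists a unit $g\in\mathcal O[\Delta]^\times$ such that $\varepsilon(\chi\psi)=\psi(g)$ for every character $\psi$ of $\Delta$.*

*Proof.* Apply lemma 0.1.1 to $\operatorname{Gal}(L/K)$ and inflate the result to $G$. This gives

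$$\chi=\sum_in_i\operatorname{Ind}_{G_i}^G\varphi_i,$$

where $c\in G_i$, $\varphi_i(c)=-1$ and $\varphi_i$ takes values in $\mathcal O$.

Fix $i$ and let $N$ be the commutator subgroup of $G_i$. Put $K'=H^{G_i}$ and $H'=H^N$. The field $K'$ is totally real because $c\in G_i$. The field $H'$ is CM because $\varphi_i(c)=-1$ forces $c\notin N$. By properties ii) and iii) of section 2.1, the module $P'=P_N$ with its induced endomorphism $A'$ represents $C_{H'}$ over $\mathbb Z_p[G_i/N]$.

Let $\xi$ be a linear character of $G_i$ with $\xi(c)=-1$. There are canonical isomorphisms

$$\big((\operatorname{Ind}_{G_i}^GV_\xi)\otimes P\big)_G\cong(V_\xi\otimes P)_{G_i}\cong(V_\xi\otimes P')_{G_i/N},$$

which identify $A_{\operatorname{Ind}\xi}$ with $A'_\xi$. The first one is functorial in $P$, and the second one is induced by $C_H\to C_{H'}$. Both are therefore compatible with $\lambda$, so that

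$$D(A_{\operatorname{Ind}\xi},\lambda_{\operatorname{Ind}\xi})=D(A'_\xi,\lambda_\xi).$$

Artin $L$-series are invariant under induction and inflation. Theorem 2.2.2 thus provides a unit $y_i\in\mathbb Z_p[G_i/N]^\times$ with

$$\varepsilon(\operatorname{Ind}_{G_i}^G\xi)=\xi(y_i)\quad\text{for all such }\xi.$$

Let $g_i\in\mathcal O[\Delta]^\times$ be the image of $y_i$ under the ring homomorphism

$$\mathbb Z_p[G_i/N]\to\mathcal O[\Delta],\qquad\sigma\mapsto\varphi_i(\sigma)\,\sigma|_F.$$

Let $\psi$ be a character of $\Delta$. Since $F$ is totally real, $\psi(c)=1$, and we may take $\xi=\varphi_i\cdot\psi|_{G_i}$. Then $\operatorname{Ind}\xi=(\operatorname{Ind}\varphi_i)\psi$ and $\xi(y_i)=\psi(g_i)$. Hence $g=\prod_ig_i^{n_i}$ has the required property. ∎

Let $M=W\otimes_{\mathcal O}\mathcal O[\Delta]$, where $G$ acts on the second factor by multiplication through $\Delta$. Then $P_M\cong P_W\otimes_{\mathcal O}\mathcal O[\Delta]$ is a free $\mathcal O[\Delta]$-module. The specialisation of $A_M$ at a character $\psi$ is $A_{\chi\psi}$.

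**Corollary 2.3.2.** *Setting A. One has $\theta_F(\chi)=g\cdot\det_{\mathcal O[\Delta]}(A_M)$, where $g\in\mathcal O[\Delta]^\times$ has augmentation $\varepsilon(\chi)$.*

*Proof.* We compare the two sides at each character $\psi$. By (0.1) and Dirichlet's theorem, the order of vanishing of $L_{S,T}(\chi\psi,s)$ at $0$ is $\dim\ker A_{\chi\psi}$. If this number is positive, both sides vanish at $\psi$. Otherwise,

$$L_{S,T}(\chi\psi,0)=\varepsilon(\chi\psi)\det(A_{\chi\psi})=\psi(g)\,\psi(\det A_M).$$

The assertion on the augmentation is the case $\psi=1$ of proposition 2.3.1. ∎

## 3 Proof of the main theorems

### 3.1 The Bockstein map

Put $\overline M=W\otimes_{\mathcal O}\mathcal O[\Delta]/I^2$. The exact sequence

$$0\to W\otimes_{\mathcal O}I/I^2\to\overline M\to W\to0\tag{3.1}$$

gives rise to a connecting homomorphism

$$b\colon\ker A_W\to\operatorname{coker}(A_W)\otimes_{\mathcal O}I/I^2.$$

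Explicitly, one lifts an element of $\ker A_W$ to $P_M$, applies $A_M$ and reduces the result.

**Lemma 3.1.1.** *There is a sign $\eta\in\{\pm1\}$, independent of all data in setting A other than $p$, such that*

$$\tau_j(b(u_i))=\eta\,\ell_{v_j,\Delta}(u_{ij})\quad\text{for all }i,j.$$

*Proof.* Write $v=v_j$ and $\tau=\tau_j$. Let $Z$ be a finitely generated $\mathbb Z_p[G]$-module. By Shapiro's lemma and base change ([FK06] proposition 1.6.5), the morphism (2.1) induces a morphism

$$[P_Z\xrightarrow{A_Z}P_Z]\to R\Gamma(K_v,Z(1))[1]$$

which is functorial in $Z$. We apply this to the three terms of (3.1). As $\tau$ is $G_v$-invariant, $\tau\otimes\mathrm{id}$ maps (3.1) equivariantly to the sequence of $G_v$-modules

$$0\to I/I^2\to\mathcal O[\Delta]/I^2\to\mathcal O\to0.$$

Naturality of connecting homomorphisms now gives a square

$$\begin{array}{ccc}\ker A_W&\xrightarrow{\ b\ }&\operatorname{coker}(A_W)\otimes_{\mathcal O}I/I^2\\ \big\downarrow&&\big\downarrow\\ H^1(K_v,\mathcal O(1))&\xrightarrow{\ \partial\ }&H^2(K_v,(I/I^2)(1))=I/I^2\end{array}$$

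which commutes up to a fixed sign. We identify the remaining three arrows, again up to fixed signs.

- The left arrow sends $u_i$ to the Kummer class of $u_{ij}$. Indeed, the norm map used in lemma 2.1.1 i) corresponds to restriction from $K_v$ to $H_w$. This restriction is injective on $H^1(-,\mathcal O(1))$, since $H^0(H_w,\mathcal O(1))=0$.
- The right arrow is $\tau\otimes\mathrm{id}$, by the description of $\operatorname{loc}_v$ on $H^1$.
- The map $\partial$ is the cup product with the homomorphism $\sigma\mapsto\sigma|_F-1\in I/I^2$. By local class field theory ([Ser79] chapter XIV, §1), it sends the class of $a\in K_v^\times$ to $\operatorname{rec}_v(a)-1$.

All the signs involved come from conventions on shifts, dualities and cup products, which are the same for all fields and places. ∎

### 3.2 The integral congruence

*Proof of theorem 1.2.1.* We use two $\mathcal O$-bases of $P_W$. On the source of $A_W$, we complete the basis $u_1,\dots,u_r$ of the saturated submodule $\ker A_W$ to a basis. On the target, we choose a basis whose first $r$ coordinate functions are $\tau_1,\dots,\tau_r$, which is possible by lemma 2.1.1 ii). There is a unit $\delta\in\mathcal O^\times$ such that the determinant of any endomorphism is $\delta$ times that of its matrix in these bases. This remains true after extending scalars.

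The matrix of $A_W$ has the form $\begin{pmatrix}0&0\\0&B\end{pmatrix}$, where the upper left block has size $r$ and $\det B\ne0$. Lemma 2.1.1 iii) gives $D(A_\chi,\lambda_\chi)=\delta\det(B)R_\infty$. Therefore

$$h=\varepsilon(\chi)\,\delta\det(B),\tag{3.2}$$

which lies in $\mathcal O$ by corollary 2.3.2.

The matrix of $A_M$ is congruent to that of $A_W$ modulo $I$. Thus all entries in its first $r$ rows and in its first $r$ columns lie in $I$. Modulo $I^2$, the entries of its upper left block are the $\tau_j(b(u_i))$.

In the Leibniz expansion of the determinant, every term lies in $I^r$. A term which uses an entry outside the two diagonal blocks lies in $I^{r+1}$. By lemma 3.1.1, it follows that

$$\det(A_M)\equiv\delta\det(B)\,\eta^rR_\Delta\pmod{I^{r+1}}.$$

Combining this with corollary 2.3.2 and (3.2), we obtain $\theta_F(\chi)\in I^r$ and

$$\theta_F(\chi)\equiv\eta^r\,h\,R_\Delta\pmod{I^{r+1}}.\tag{3.3}$$

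It remains to show that $\eta=1$, for which one example suffices. Let $K=\mathbb Q$, let $L$ be an imaginary quadratic field in which $p$ does not split, and let $\chi$ be its quadratic character. Choose a prime $v$ which splits in $L$. Let $S$ consist of $\infty$, $p$, $v$ and the ramified primes, and take $F=K_n$. Then $r=1$ and

$$\theta_F(\chi)=(1-\operatorname{Frob}_v)\,\theta',$$

where $\theta'\in\mathcal O[\Delta]$ is the analogous element for $S\setminus\{v\}$. Its augmentation $h'=L_{S\setminus\{v\},T}(\chi,0)$ is non-zero and independent of $n$.

Put $m=\operatorname{ord}_v(u_{11})$. Then

$$L^*_{S,T}(\chi,0)=h'\log v,\qquad R_\infty=m\log v,\qquad R_\Delta=m(1-\operatorname{Frob}_v).$$

Hence both $\theta_F(\chi)$ and $hR_\Delta$ are congruent to $h'(1-\operatorname{Frob}_v)$ modulo $I^2$. By (3.3), the element $(1-\eta)h'\otimes\operatorname{Frob}_v$ vanishes in $\mathcal O\otimes\operatorname{Gal}(K_n/\mathbb Q)\cong I/I^2$ for every $n$. The order of $\operatorname{Frob}_v$ is unbounded as $n$ grows, so $\eta=1$. ∎

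### 3.3 Passage to the cyclotomic tower

*Proof of theorem 1.2.2.* Since $S\supseteq S_p$, theorem 1.2.1 applies to $F=K_n$ for every $n$, with the same $u_{ij}$ and $h$. The elements $\theta_{K_n}(\chi)$ are determined by their values at characters, so they are compatible under projection. Their limit is an element $\theta_\infty\in\mathcal O[[\Gamma]]$ such that

$$\psi(\theta_\infty)=L_{S,T}(\chi\psi,0)$$

for all characters $\psi$ of $\Gamma$ of finite order.

We first identify $\theta_\infty$ with the $p$-adic $L$-function. Take a decomposition $\chi=\sum_in_i\operatorname{Ind}\varphi_i$ as in lemma 0.1.1. The places in $S_f$ have open decomposition groups in $\Gamma$. Consequently, for almost all $\psi$, none of the characters $\varphi_i\psi$ is trivial on the decomposition group of a place above $S_f$. For such $\psi$, the values $\psi(\theta_{\varphi_i})$ are non-zero by (0.1) and (0.2), and Artin formalism gives

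$$\psi(\theta_\infty)=\prod_i\psi(\theta_{\varphi_i})^{n_i}.$$

By the Weierstrass preparation theorem, a non-zero element of $\mathcal O[[\Gamma]]$ vanishes at only finitely many characters. After clearing denominators, we conclude that $\theta_\infty=\prod_i\theta_{\varphi_i}^{n_i}$. By (0.2), this means that

$$\kappa^{-s}(\theta_\infty)=L_{p,S,T}(\chi\omega,s)\tag{3.4}$$

as meromorphic functions. In particular, the right-hand side is analytic at $0$.

Let $I_\infty$ be the augmentation ideal of $\mathcal O[[\Gamma]]$. Write $u_{ij}=\sum_kc_k\otimes a_k$ with $c_k\in\mathcal O$ and $a_k\in K_{v_j}^\times$, and put

$$x_{ij}=\sum_kc_k\big(1-\operatorname{rec}_{v_j}(a_k)\big)\in I_\infty.$$

By theorem 1.2.1, the element $\theta_\infty-h\det(x_{ij})$ lies in the image of $I_\infty^{r+1}$ at every finite layer. This ideal is closed, so

$$\theta_\infty\equiv h\det(x_{ij})\pmod{I_\infty^{r+1}}.$$

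For $\sigma\in\Gamma$ one has $\kappa^{-s}(1-\sigma)=s\log_p\kappa(\sigma)+O(s^2)$. Hence $\kappa^{-s}(x_{ij})=s\,\ell_{v_j,p}(u_{ij})+O(s^2)$, and elements of $I_\infty^{r+1}$ give functions which are $O(s^{r+1})$. Together with (3.4), this yields

$$L_{p,S,T}(\chi\omega,s)=h\,R_p\,s^r+O(s^{r+1})=\frac{R_p}{R_\infty}L^*_{S,T}(\chi,0)\,s^r+O(s^{r+1}).$$

The complex and $p$-adic factors at $T$ have the same non-zero value at $0$. Dividing by them proves the theorem. ∎

## 4 Relation to existing results and new cases

Theorem 1.2.2 removes the hypothesis on orders of vanishing from [Bur20] theorem 2.6. It also gives the following, which includes Gross's conjecture in its entirety when $r\le1$.

**Corollary 4.1.** *Setting A with $S\supseteq S_p$. The following hold:*

*i) $L_{p,S}(\chi\omega,0)=L_S(\chi,0)$.*

*ii) The order of $L_{p,S}(\chi\omega,s)$ at $0$ is at least $r$, with equality if and only if $R_p\neq0$.*

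*iii) If $r\le1$, then that order is exactly $r$ and the leading coefficient is $L_S^*(\chi,0)R_p/R_\infty$.*

*Proof.* Parts i) and ii) are immediate from theorem 1.2.2. Part iii) follows because $R_p\ne0$ for $r\le1$, which Gross deduced from the Baker–Brumer theorem ([Gro81] proposition 2.13). ∎

**Remark 4.2.**

i) For odd $p$, part i) of the corollary is the theorem of Ellerbrock and Nickel [EN], and part ii) is due to Burns [Bur20]. The above proof also covers $p=2$. For a general non-monomial character, the value of the derivative in part iii) was previously known only conditionally.

ii) The results apply to non-solvable extensions. For instance, let $L$ be the compositum of a totally real $A_5$-extension of $\mathbb Q$ and an imaginary quadratic field. Let $\chi$ be the product of an irreducible character of degree $3$ with the quadratic character. It is not monomial. If $p$ splits completely in $L$, it contributes $3$ to $r$, and theorem 1.2.2 computes the corresponding Taylor coefficient without any information on the $p$-adic regulators of $L$ or its subfields. □
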